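\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{geometry,amssymb,mathtools}

\title{The Arithmetic Fundamental Lemma for unitary Friedberg--Jacquet cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem*{remark}{Remark}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\bT}{\mathbf T}
\newcommand{\bn}{\mathbf n}
\newcommand{\bc}{\mathbf c}
\newcommand{\one}{\mathbf 1}
\newcommand{\Wey}{\mathsf W}
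\newcommand{\GL}{\mathrm{GL}}
\newcommand{\U}{\mathrm U}
\newcommand{\Herm}{\mathrm{Herm}}
\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Den}{Den}
\DeclareMathOperator{\Sat}{Sat}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\begin{abstract}
We formulate and prove an arithmetic fundamental lemma for the symmetric pair $(\U(2n),\U(n)\times\U(n))$, in every rank and every odd residue characteristic. It identifies stable sums of intersection numbers of Friedberg--Jacquet cycles on unitary Rapoport--Zink spaces with derivatives of the orbital integrals on $\GL(2n)$ introduced by Leslie, Xiao and Zhang. We treat the whole spherical Hecke algebra, and also the endoscopic sums. The proof compares these orbital integrals with products of two Hermitian Siegel series.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{LXZ1} and \cite{LXZ2}, Leslie, Xiao and Zhang generalize Waldspurger's theorem on toric periods by comparing the relative trace formula for $\U(n)\times\U(n)\subset\U(2n)$ with one on $\GL(2n)$. The same pair of unitary groups defines cycles in the arithmetic middle dimension on Shimura varieties, and one expects a Gross--Zagier formula for them; see \cite{Z3} for a survey of such formulas. An approach by relative trace formulas leads to the following local question.

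\begin{problem}\label{problem}
Express the intersection numbers of the cycles attached to $\U(n)\times\U(n)\subset\U(2n)$ at an inert prime as derivatives of the orbital integrals on $\GL(2n)$.
\end{problem}

For $n=1$ the intersection numbers were computed by Gross \cite{Gr}. For the Gan--Gross--Prasad cycles, the analogous statement is the arithmetic fundamental lemma of W.~Zhang \cite{Z2}. There the generic stabilizers are trivial, whereas here they are tori, so endoscopy intervenes. The known local identities for our pair are the fundamental lemmas of \cite{Le} and \cite{LXZ1}, which concern values of orbital integrals and not their derivatives. We know of no earlier solution of problem \ref{problem} for $n>1$. In this paper we solve it for all $n$ and all spherical test functions.

Let $F$ be a finite extension of $\mathbb Q_p$, with $p$ odd and residue field of order $q$, and let $E/F$ be the unramified quadratic extension. A Hermitian space is \emph{split} if it contains a self-dual lattice. Let $\mathcal N$ be the unitary Rapoport--Zink space of signature $(1,2n-1)$ with self-dual level. Its space $\mathbb V$ of special quasi-homomorphisms is the non-split Hermitian space of dimension $2n$. Every lattice $L\subset\mathbb V$ of rank $n$ defines a derived Kudla--Rapoport cycle $\cZ(L)$.

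Let $\cM^+$ be the space of finitely supported functions on the isometry classes of integral non-degenerate Hermitian lattices of rank $n$. For $\phi\in\cM^+$ and a non-degenerate subspace $W\subset\mathbb V$ of dimension $n$, put
$$\cZ(W,\phi)=\sum_{L\subset W}\phi(L)\cZ(L).$$
Let $1_0$ be the characteristic function of the self-dual lattices. For split $W$, the cycle $\cZ(W,1_0)$ is the \emph{Friedberg--Jacquet cycle} of $\U(W)\times\U(W^\perp)$. It is a sum of copies of the Rapoport--Zink space of signature $(1,n-1)$.

Suppose $W$ is split, and let $W'$ be a second subspace of dimension $n$. Let $A$ and $-B$ be the forms on $W'$ pulled back by the projections to $W$ and $W^\perp$, so that the form on $W'$ is $A-B$. The pair $(W,W')$ is \emph{regular} if $B$ is non-degenerate and $y=B^{-1}A$ has distinct eigenvalues, none equal to $0$ or $1$. Then the valuation $v(y)$ of $\det y$ is odd. The stabilizer of the pair in $\U(\mathbb V)$ is a torus. Choose a discrete complement $\Gamma$ to its maximal compact subgroup. The intersection number of $\cZ(W,1_0)$ and $\cZ(W',\phi)$ is
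\begin{equation}\label{defint}
\Int(W,W',\phi)=\sum_{(L_0,L)\bmod\Gamma}\phi(L)\,\chi\big(\mathcal N,\cZ(L_0)\cdot\cZ(L)\big),
\end{equation}
where $L_0\subset W$ is self-dual and $L\subset W'$.

To a spherical Hecke function $f$ on $\GL_{2n}(F)$ we attach an orbital integral $\Orb(y,f,s_1,s_2)$ in (\ref{deforb}), and a function $\phi_f\in\cM^+$ in definition \ref{match}. The map $f\mapsto\phi_f$ is defined by Satake transforms. It is surjective and sends the unit to $1_0$.

\begin{theorem}\label{intro main}
Let $y$ be regular with $v(y)$ odd. For every $f$ we have $\Orb(y,f,0,0)=0$ and
$$\frac{d}{ds}\Orb(y,f,0,s)\Big|_{s=0}=2\log q\sum_{(W,W')}\Int(W,W',\phi_f),$$
where the sum is over the $\U(\mathbb V)$-orbits of pairs with invariant $y$.
\end{theorem}

This is the stable case of theorem \ref{Main}. That theorem also computes the sums weighted by an endoscopic character $\kappa$, as derivatives of orbital integrals on $\GL(2a)\times\GL(2b)$ with $a+b=n$. It therefore determines each number $\Int(W,W',\phi)$ separately. Our results are local, and we do not compare the cycles $\cZ(W',\phi)$ with translates under the integral Hecke correspondences of \cite{LRZ}.

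\bigbreak

The proof rests on an identity that holds for all values of the complex parameters (theorem \ref{Family}). Let $D(s,A)$ be the normalized Hermitian Siegel series. In the stable case the identity reads as follows.

\begin{theorem}\label{intro family}
For every regular $y$ and every $f$,
$$\Orb(y,f,s_1,s_2)=\sum_{(A,B)}\ \sum_{L\bmod\Gamma}\phi_f\big((A-B)|_L\big)\,D(s_1,A|_L)\,D(s_2,B|_L),$$
where $(A,B)$ runs over the classes of pairs of Hermitian forms with invariant $y$.
\end{theorem}

For $n=1$, the derivative of the right side is the product of a representation number and a derived divisor sum, as in \cite{GZ}. In general the theorem of Li and Zhang \cite{LZ} turns it into (\ref{defint}).

To prove theorem \ref{intro family}, we write the Fourier transform on $2n\times2n$ matrices as a product of four Fourier transforms on $n\times n$ blocks. Each of them can be transferred to the unitary side, where their product can be evaluated on Siegel series. On the general linear side it multiplies Satake transforms by the Godement--Jacquet $\gamma$-factor, whose coefficients generate the Hecke algebra up to central translations. This reduces the theorem to the unit function. The decomposition into partial Fourier transforms is modelled on Jacquet's work on Kloosterman integrals \cite{Ja}. In that setting, Mao and Wan \cite{MW} have used $\gamma$-factors in the same way to pass from the unit to all spherical functions.

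\bigbreak

Besides \cite{LZ}, we quote three groups of results. The first is the Jacquet--Rallis transfer with its fundamental lemma \cite{Z1,Y,BP}, to which we apply Xiao's identity for nilpotent orbital integrals \cite{X}. The second is the compatibility of endoscopic transfer with Fourier transforms \cite{Wa1}. The third is Hironaka's harmonic analysis on Hermitian forms \cite{H1,H2}. The stable case of our proposition \ref{two} is the main local theorem of \cite{LXZ1}.

Section \ref{review} collects what we need about transfer, and section \ref{spherical} what we need about spherical functions. Section \ref{unit} treats the unit function and section \ref{hecke} treats general Hecke functions. The intersection numbers are computed in section \ref{final}.

We write $O$ for the ring of integers of $F$ and $\varpi$ for a uniformizer, and we put
$$t=-q^{-1},\qquad c=(-1)^{n-1}q^n,\qquad \xi=(-1)^{n-1}q^{n-1/2}.$$
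The valuation of the determinant of a matrix, or of the norm of an element of an \'etale $F$-algebra, is denoted by $v$. We fix an additive character $\psi$ of $F$ with conductor $O$. Fourier transforms on spaces of matrices use the kernel $\psi(\tr xy)$ and the self-dual measure.

\section{Review of the transfer of orbital integrals}\label{review}

A \emph{regular element} is a generator $y$ of an \'etale $F$-algebra $\cA=\prod F_i$ of degree $n$ such that $y$ and $y-1$ are invertible. We identify it with its characteristic polynomial. Let $S_1=\{i: F_i\nsupseteq E\}$ and $S_2=\{i:F_i\supseteq E\}$.

Fix $a,b\geq0$ with $a+b=n$. From now on $y$ comes with a decomposition $\cA=\cA'\times\cA''$ into algebras of degrees $a$ and $b$, and we write $y=(y',y'')$. The \emph{stable case} is $b=0$. Put $M=\GL_a(F)\times\GL_b(F)$, with Lie algebra $\mathfrak m$, and $M_2=\GL_{2a}(F)\times\GL_{2b}(F)$. For an element of $M$, $M_2$ or $\cA^\times$, let $v'$ and $v''$ be the valuations of its two components, so $v=v'+v''$. Define characters of $M$ and of $\cA^\times$ by
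$$\varepsilon=(-1)^{(a-1)v'+(b-1)v''},\qquad\theta=t^{bv'+av''},\qquad\rho=(-1)^{v''}\varepsilon\theta.$$
Let $r(y)$ be the valuation of the resultant of the characteristic polynomials of $y'$ and $y''$. We will use the relations
\begin{equation}\label{chars}
t^{r(y)}=\theta(y)\,t^{r(y^{-1})},\qquad \theta c^{v}=\varepsilon q^{av'+bv''},\qquad \rho=\big((-1)^{n-1}q^{-b}\big)^{v'}\big((-1)^nq^{-a}\big)^{v''}.
\end{equation}

\subsection{General linear case}

Let $R_y=O+Oy+\dots+Oy^{n-1}$. For a lattice $\Lambda\subset\cA$, let $[\Lambda:R_y]\in\mathbb Z$ be the relative length. Give $\cA^\times$ the measure for which the units of the maximal order $O_\cA$ have volume $1$. When $b=0$, put
$$\omega_y(\Lambda)=(-1)^{[\Lambda:R_y]}\,\frac{\int_{\cA^\times\cap\Lambda}X^{v(x)}d^\times x}{\int_{\cA^\times\cap O_\cA}X^{v(x)}d^\times x}\bigg|_{X=-1}.$$
The quotient is a Laurent polynomial in $X$, by Tate's theory. For general $(a,b)$, lattices in $\cA$ are of the form $\Lambda'\oplus\Lambda''$ unless we say otherwise, and $\omega_y(\Lambda)=\omega_{y'}(\Lambda')\omega_{y''}(\Lambda'')$. The function $\omega_y$ is $\cA^\times$-invariant, and
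\begin{equation}\label{omega}
\omega_{y^{-1}}=\varepsilon(y)\,\omega_y,\qquad\omega_{\varpi y}=(-1)^{\binom a2+\binom b2}\omega_y.
\end{equation}
Let $\Gamma_\cA\subset\cA^\times$ be generated by uniformizers of the $F_i$. For a function $f$ on $\mathfrak m$ or $M$ that is invariant under conjugation by $M(O)$, put
$$N(y;f)=\sum_{\Lambda\bmod\Gamma_\cA}\omega_y(\Lambda)f(y|_\Lambda),$$
where $y|_\Lambda$ is the matrix of $y$ in a basis of $\Lambda$. For $b=0$ this is the mirabolic orbital integral of \cite{LXZ1}.

Now take four lattices $\Lambda_1,\dots,\Lambda_4$. Write the endomorphism $g_y=\left(\begin{smallmatrix}y&1\\1&1\end{smallmatrix}\right)$ of $\cA^2$ using bases of $\Lambda_1,\Lambda_2$ in the source and of $\Lambda_3,\Lambda_4$ in the target. We obtain
$$g=\begin{pmatrix}x_1&x_3\\x_4&x_2\end{pmatrix}\in M_2,\qquad x_k\in M,\qquad x_1x_4^{-1}x_2x_3^{-1}=y|_{\Lambda_3}.$$
Put $i_k=v(x_k)$. If $\ell_k$ is the length of $\Lambda_k$ relative to a fixed lattice, then
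\begin{equation}\label{indices}
\begin{gathered}
i_1=v(y)+\ell_3-\ell_1,\quad i_2=\ell_4-\ell_2,\quad i_3=\ell_3-\ell_2,\quad i_4=\ell_4-\ell_1,\\
v(g)=i_3+i_4+v(y-1).
\end{gathered}
\end{equation}
These formulas also hold in each of the two components. For $f$ in the spherical Hecke algebra of $M_2$, define
\begin{equation}\label{deforb}
\Orb(y,f,s_1,s_2)=\varepsilon(y-1)\sum_{(\Lambda_k)\bmod\Gamma_\cA}f(g)\,\omega_y(\Lambda_3)\,(-1)^{i_1+i_3}q^{-s_1(i_1-i_2)-s_2(i_3-i_4)}.
\end{equation}
The sum is finite: on the support of $f$, (\ref{indices}) confines the $x_k$ to a compact subset of $M$. For $f=f'\otimes f''$ it is the product of the corresponding sums for $(y',f')$ and $(y'',f'')$.

For $b=0$, (\ref{deforb}) is the orbital integral of $f\otimes1_{O^n}$ in the split-inert comparison of \cite[\S3.2]{LXZ2}, divided by the abelian $L$-factor and evaluated at $s_0=0$. We have changed their two remaining variables linearly and fixed our own normalization of the transfer factor.

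\subsection{Unitary case}

For $\beta\in\cA^\times$, let $\langle\beta\rangle$ be the Hermitian form $\tr_{\cA_E/E}(\beta\bar xx')$ on $\cA_E=\cA\otimes_FE$. The Hermitian spaces with a self-adjoint operator of invariant $y$ are the $\langle\beta\rangle$, where $\beta$ runs over
$$\cA^\times/\mathrm{Nm}(\cA_E^\times)\simeq(\mathbb Z/2\mathbb Z)^{S_1}.$$
Their automorphism group is the norm one torus $T$ of $\cA_E/\cA$. We give its maximal compact subgroup volume $1$ and choose a discrete complement $\Gamma$. Put $\kappa(\beta)=1$ if the space $\langle\beta''\rangle$ is split, and $\kappa(\beta)=-1$ otherwise. Then $\kappa(\beta x)=(-1)^{v''(x)}\kappa(\beta)$.

Let $W_0$ and $W_1$ be the split and the non-split space of dimension $n$, and let $\mathfrak u(W_j)$ be the space of self-adjoint operators. Fix Haar measures on the $\U(W_j)$, with volume $1$ for the stabilizer of a self-dual lattice in $W_0$. For $\phi=(\phi_0,\phi_1)$ with $\phi_j\in C_c^\infty(\mathfrak u(W_j))$, put
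$$I(y;\phi)=t^{r(y)}\sum_\beta\kappa(\beta)\int_{T\backslash\U(\langle\beta\rangle)}\phi_{j(\beta)}(h^{-1}yh)\,dh,\qquad\widehat\phi=(\widehat\phi_0,(-1)^{n-1}\widehat\phi_1),$$
where $\langle\beta\rangle\simeq W_{j(\beta)}$. Both $N$ and $I$ make sense for every generator $y$. They are locally constant, so they are determined by their values at regular elements.

\subsection{The transfer}

Let $\cO_n$ be the space of the functions $I(\phi)$ in the stable case, and let $\cO_0=\mathbb C$. Put $\cO=\cO_a\otimes\cO_b$, viewed as a space of functions of $y=(y',y'')$.

\begin{theorem}[Endoscopic Transfer]\label{LS}
There are linear operators $\mathfrak F_m$ on $\cO_m$ with the following property. For all $(a,b)$ and all $\phi$, we have $I(\phi)\in\cO$ and $I(\widehat\phi)=\mathfrak FI(\phi)$, where $\mathfrak F=\mathfrak F_a\otimes\mathfrak F_b$.
\end{theorem}

\begin{proof}
On each $\mathfrak u(W_j)$, the function $t^{r(y)}\kappa(\beta)$ is a Langlands--Shelstad transfer factor for the quasi-split group $\U(a)\times\U(b)$; see \cite[\S3.3]{X}. Transfer exists, and it commutes with Fourier transforms up to the ratio of the Weil indices of the two Lie algebras. This is proved in \cite{Wa1}, given \cite{LN,Wa2}, and also in \cite{X}. The form $\tr xy$ is unimodular on a lattice in $\mathfrak u(W_0)$, so its Weil index is $1$. On $\mathfrak u(W_1)$ it is the sum of a unimodular form and $n-1$ copies of $\varpi\mathrm{Nm}_{E/F}$, so its Weil index is $(-1)^{n-1}$. The case $b=0$ shows that $\mathfrak F_n$ is well defined, and the general case gives the theorem.
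\end{proof}

In the rest of this subsection, $\Lambda$ denotes an arbitrary lattice in $\cA$, and $\Lambda^\vee$ its dual for the trace form. Let $f\in C_c^\infty(\mathfrak{gl}_n(F))$ be invariant under conjugation by $\GL_n(O)$. A pair $\Phi_j\in C_c^\infty(\mathfrak u(W_j)\times W_j)$ is a Jacquet--Rallis transfer of $f\otimes1_{O^n}\otimes1_{O^n}$ if, for all $y$ and all $\beta\in\cA^\times$,
\begin{equation}\label{JReq}
\int_{\U(\langle\beta\rangle)}\Phi_{j(\beta)}(h^{-1}yh,h^{-1}\cdot1)\,dh=\sum_\Lambda(-1)^{[\Lambda:R_y]}f(y|_\Lambda)\,1_\Lambda(1)\,1_{\Lambda^\vee}(\beta).
\end{equation}

\begin{theorem}[Jacquet--Rallis Transfer]\label{JR}
Such a pair exists for every $f$. If $(\Phi_0,\Phi_1)$ works for $f$, then $(\widehat\Phi_0,(-1)^{n-1}\widehat\Phi_1)$ works for $\widehat f$, where the Fourier transform is taken in the first variable. For $f=1_{\mathfrak{gl}_n(O)}$ one can take $\Phi_1=0$ and $\Phi_0$ the characteristic function of the integral points.
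\end{theorem}

\begin{proof}
The first two statements are in \cite{Wei1}, with the sign as corrected in \cite[\S2.3]{X}, up to a constant independent of $f$. The last is the fundamental lemma \cite{Y,BP}. It shows that the constant is $1$.
\end{proof}

\begin{proposition}\label{mirabolic}
\textup{(1)} If $f\in C_c^\infty(\mathfrak m)$ is invariant under conjugation by $M(O)$, then $N(f)\in\cO$ and $N(\widehat f)=\mathfrak FN(f)$.

\textup{(2)} We have $I\big((1_{\mathfrak u(W_0)(O)},0)\big)=N(1_{\mathfrak m(O)})$.
\end{proposition}

\begin{proof}
This follows from Xiao's nilpotent identity and parabolic descent \cite[\S\S4--5]{X}. We go through the argument to fix the constants. In (\ref{JReq}), replace $\beta$ by $\beta\,\mathrm{Nm}(e)$ with $e\in\cA_E^\times$ close to $0$. On the left this replaces the vector $1$ by $e$. The right side becomes
$$\sum_{\Lambda\bmod\Gamma_\cA}(-1)^{[\Lambda:R_y]}f(y|_\Lambda)\int_{\cA^\times}1_\Lambda(x)\,1_{\Lambda^\vee}\big(\beta\,\mathrm{Nm}(e)/x\big)(-1)^{v(x)}d^\times x.$$
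By the germ expansion for tori \cite[Lemma 4.1]{X}, both sides are polynomials of degree at most one in each of the valuations of $\mathrm{Nm}(e_i)$, $i\in S_2$. Comparing the top coefficients gives
\begin{equation}\label{germ}
\int_{T\backslash\U(\langle\beta\rangle)}\Phi_{j(\beta)}(h^{-1}yh,0)\,dh=\sum_{J\subset S_1}(-1)^{v(\beta_J)}\sum_{\Lambda\bmod\Gamma_\cA}(-1)^{[\Lambda:R_y]}f(y|_\Lambda)z_J(\Lambda).
\end{equation}
Here $z_J(\Lambda)$ is the integral of $1_\Lambda(x_{S_1\setminus J})1_{\Lambda^\vee}(x_J)(-1)^{v(x)}$ over $\prod_{S_1}F_i^\times$, defined by analytic continuation.

Suppose $b=0$ and sum over $\beta$. Only $J=\emptyset$ survives, and $2^{|S_1|}(-1)^{[\Lambda:R_y]}z_\emptyset(\Lambda)=\omega_y(\Lambda)$. So $N(f)=I(\Phi(\cdot,0))$, and theorem \ref{JR} gives (1). For general $(a,b)$, take tensor products.

For (2), take $f=1_{\mathfrak{gl}_n(O)}$ and sum (\ref{germ}) against $\kappa(\beta)$. The surviving $J$ consists of the indices in $S_1$ that belong to $\cA''$. Let $\Lambda'=\Lambda\cap\cA'$, and let $\Lambda''$ be the image of $\Lambda$ in $\cA''$. Then $z_J(\Lambda)=z_\emptyset(\Lambda')z_\emptyset(\Lambda''^\vee)$. Each pair $(\Lambda',\Lambda'')$ of $y$-stable lattices comes from $q^{r(y)}$ lattices $\Lambda$ stable under $y$. For these,
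$$(-1)^{[\Lambda:R_y]}=\kappa(1)\,(-1)^{r(y)+[\Lambda':R_{y'}]+[\Lambda''^\vee:R_{y''}]},$$
because $\kappa(1)=(-1)^{[R_{y''}^\vee:R_{y''}]}$. Since $t^{r(y)}(-q)^{r(y)}=1$, this proves (2).
\end{proof}

\subsection{Pairs of Hermitian forms}

Let $\Herm$ be the space of $n\times n$ Hermitian matrices, $\Herm^\circ$ the subset of invertible ones, and $K=\GL_n(O_E)$, which has volume $1$. For a function $\Phi(A,B)$ on $\Herm^\circ\times\Herm^\circ$, put
$$I(y;\Phi)=t^{r(y)}\sum_\beta\kappa(\beta)\int_{T\backslash\GL_n(E)}\Phi\big(h^*\langle\beta y\rangle h,\,h^*\langle\beta\rangle h\big)\,dh.$$
If $\Phi$ is $K$-invariant, the integral is a sum over the lattices $L\subset\cA_E$ modulo $\Gamma$.

For Schwartz functions $\phi$ on $\Herm$ and $f$ on $\mathfrak{gl}_m(F)$, define functions on the invertible elements by
$$\bT\phi(A)=c^{v(A)}\widehat\phi(A^{-1}),\qquad\bT f(g)=q^{mv(g)}\widehat f(g^{-1})=\int f(gx)\psi(\tr x)\,dx.$$
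On a product of matrix algebras we apply $\bT$ to each factor. It commutes with left and right translations. We write $f^\vee(g)=f(g^{-1})$. On functions of $y$, define
$$\tau\Omega(y)=\theta(y)c^{v(y)}(\mathfrak F\Omega)(y^{-1})\quad(\Omega\in\cO),\qquad\sigma\Omega(y)=(-1)^{v''(y)}\theta(y)\,\Omega(y^{-1}).$$
Note that $\sigma^2=1$.

\begin{lemma}\label{tau}
\textup{(1)} Let $\Phi\in C_c^\infty(\Herm\times\Herm^\circ)$, and let $\bT$ act on its first variable. Then $I(\Phi)\in\cO$ and $I(\bT\Phi)=\tau I(\Phi)$. For $f$ as in proposition \textup{\ref{mirabolic}}, $N(\bT f)=\tau N(f)$.

\textup{(2)} Exchanging the two variables of $\Phi$ replaces $I(\Phi)$ by $\sigma I(\Phi)$. Also $N(\rho f^\vee)=\sigma N(f)$.
\end{lemma}

\begin{proof}
The statements about $N$ follow from proposition \ref{mirabolic}, (\ref{chars}) and (\ref{omega}). Exchanging $A$ and $B$ replaces $(\beta,y)$ by $(\beta y,y^{-1})$, which gives the rest of (2).

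Let $B_j$ be a Gram matrix of $W_j$. Choose a locally constant cutoff function $\alpha_j$ on $\GL_n(E)$ whose integral over each coset $\U(W_j)h$ is $1$. Put
$$\phi_j(x)=\int_{\GL_n(E)}\alpha_j(h)\,\Phi(h^*B_jxh,h^*B_jh)\,dh.$$
Then $I(\phi)=I(\Phi)$. For fixed $B$, the self-dual measure on the $B$-self-adjoint operators $x$ is $q^{nv(B)}dA$ in the coordinate $A=Bx$. Also $\tr(xx')=\tr\big(A(Bx'^{-1})^{-1}\big)$. So $\widehat\phi(x^{-1})$, including its sign on $W_1$, is given by the same formula with $\Phi$ replaced by $c^{v(B)}\widehat\Phi(A^{-1},B)$. Hence
$$I(y^{-1};\widehat\phi)=\theta(y)^{-1}c^{-v(y)}I(y;\bT\Phi).$$
Now apply theorem \ref{LS}.
\end{proof}

\section{Spherical functions}\label{spherical}

\subsection{The Hironaka and Satake transforms}

Let $\cR_m=\mathbb C[z_1^{\pm1},\dots,z_m^{\pm1}]^{S_m}$, graded by degree. Let $e_k$, $h_k$, $p_k$ be the elementary, complete and power sum symmetric polynomials. For decreasing $\mu\in\mathbb Z^m$, let $P_\mu(z;t)$ be the Hall--Littlewood polynomial \cite[Ch.~III]{M1}, and put $\bn(\mu)=\sum(i-1)\mu_i$. Put
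$$\zeta(z)=\prod_i(1-z_i)^{-1},\qquad\gamma(z)=\frac{\zeta(1/qz)}{\zeta(z)},\qquad\bc_A(z)=\prod_{i<j}\frac{1-tz_j/z_i}{1-z_j/z_i}.$$
Here $1/qz$ is the tuple with entries $(qz_i)^{-1}$, and we expand $\gamma$ in decreasing degrees.

The matrices $\varpi^\mu$ represent the $K$-orbits in $\Herm^\circ$, and we call $\mu$ the \emph{type}. For a $K$-invariant $\phi$ on $\Herm^\circ$ and a spherical $f$ on $\GL_m(F)$, put
$$\cH\phi=\sum_\mu\phi(\varpi^\mu)\,t^{\bn(\mu)}P_\mu(z;t),\qquad\cS f=\sum_\mu f(\varpi^\mu)\,q^{-\bn(\mu)}P_\mu(z;q^{-1}).$$
On compactly supported functions these are bijections onto $\cR_n$ and $\cR_m$. We also apply them to functions whose restriction to each set $\{v=d\}$ has compact support, and obtain formal series. The usual Satake transform is $S(f)(z)=\cS f(q^{(m-1)/2}z)$, so $\cS$ is multiplicative. Directly from the definitions,
\begin{equation}\label{inversion}
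\cH(\phi^\vee)(z)=\cH\phi(t^{1-n}/z),\qquad\cS(f^\vee)(z)=\cS f(q^{m-1}/z).
\end{equation}
The Cauchy identity and the principal specialization in \cite[Ch.~III]{M1} give
\begin{equation}\label{Mac}
\sum_\lambda t^{\bn(\lambda)}\prod_{j=0}^{l(\lambda)-1}(1-t^{-j}X)\,P_\lambda(z;t)=\frac{\zeta(z)}{\zeta(Xz)}.
\end{equation}
Here and below, $\lambda$ denotes a partition with $l=l(\lambda)\leq n$ non-zero parts. In particular, the characteristic function of the integral matrices has transform $\zeta$, on both sides.

Let $E_\lambda$ be the characteristic function of $K\cdot\varpi^{-\lambda}+\Herm(O)$, and put
$$R_\lambda(z)=\sum_{w\in S_n}w\Big(z^\lambda\prod_{j\leq l}\Big(1-\frac1{qz_j}\Big)\bc_A(z)\Big).$$

\begin{lemma}\label{Elambda}
$\cH E_\lambda$ is a non-zero multiple of $\zeta(z)R_\lambda(1/qz)$.
\end{lemma}

\begin{proof}
The types in the support of $E_\lambda$ are $\mu=(\mu_+,-\lambda_l,\dots,-\lambda_1)$, where $\mu_+$ is any partition with at most $n-l$ parts. The difference $\bn(\mu)-\bn(\mu_+)$ is constant. The coset formula for $P_\mu$ gives
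$$P_\mu(z;t)=\sum_{|J|=l}P_{\mu_+}(z_{J^c};t)\,P_\lambda(z_J^{-1};t)\prod_{i\notin J,\ j\in J}\frac{z_i-tz_j}{z_i-z_j}.$$
By (\ref{Mac}), summing over $\mu_+$ replaces the first factor by $\zeta(z)\prod_{j\in J}(1-z_j)$. The remaining sum over $J$ is a multiple of $R_\lambda(1/qz)$, as one sees by summing first over $S_l\times S_{n-l}$ in the definition of $R_\lambda$.
\end{proof}

\begin{theorem}[Hironaka]\label{Hir}
\textup{(1)} View $\phi$ as a function of Hermitian lattices. Summing $\phi$ over the lattices that contain a given one with colength $k$ multiplies $\cH\phi$ by $h_k(z_1^2,\dots,z_n^2)$.

\textup{(2)} Let $\phi\in C_c^\infty(\Herm)$ be $K$-invariant. Then $\cH\phi=\zeta(z)G(z)$ with $G\in\cR_n$, and
$$\cH\widehat\phi=\zeta(z)G(1/qz),\qquad\cH(\bT\phi)=\zeta(1/qz)G(z).$$
The same holds for $\cS$ and spherical Schwartz functions on $\mathfrak{gl}_m(F)$. In particular, on compactly supported functions on $\Herm^\circ$ or $\GL_m(F)$, the operator $\bT$ multiplies the transform by $\gamma$.
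\end{theorem}

\begin{proof}
We translate the results of \cite{H1,H2} into our normalization. Let $d_i(A)$ be the upper left principal minors, and put
$$Z(\phi)=\int_{\Herm}\phi(A)\prod_iu_i^{v(d_i(A))-v(d_{i-1}(A))}dA,\qquad z_i=q^{-1}t^{n-i}u_i.$$
The explicit formula for spherical functions in \cite{H1} says that $Z(\phi)=\cH\phi(z)\,Z(1_0)$. Part (1) is the Hecke equivariance of $Z$.

The dilates of the $E_\lambda$ span the $K$-invariant Schwartz functions, so lemma \ref{Elambda} gives $G\in\cR_n$. The functional equation of \cite{H2} says that the rational function $Z(\bT\phi)/Z(\phi)$ is independent of $\phi$. By (\ref{inversion}), $\cH(\bT\phi)(z)=\cH\widehat\phi(1/qz)$. Taking $\phi=1_{\Herm(O)}$ shows that the ratio is $\gamma$, which proves (2). For $\mathfrak{gl}_m$, use \cite{GJ} instead.

Since the sign in $c$ matters, we recall how it enters the functional equation. Write
$$A=\begin{pmatrix}x_0&x^*\\x&A_1+xx^*/x_0\end{pmatrix},\qquad\phi_{x_0}(A_1)=\int\phi(A)\,dx.$$
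For invertible $A_1'$, Weil's formula for the Gaussian $\psi(-x^*A_1'x/x_0)$ shows that $t^{(1-n)v(x_0)}\widehat{\phi_{x_0}}(A_1')$ extends to a Schwartz function of $x_0$. Its Fourier transform at $x_0'$ is
$$t^{-v(A_1')}\int\widehat\phi\begin{pmatrix}x_0'+x'^*A_1'^{-1}x'&x'^*\\x'&A_1'\end{pmatrix}dx'.$$
So the equation in rank $n$ is the composite of the equation in rank $n-1$ with Tate's, and each step multiplies the constant $c$ by $t^{-1}$. This gives $c=qt^{1-n}$, as we defined it.
\end{proof}

Let $\chi_\lambda$ be the multiple of $\widehat E_\lambda$ with
\begin{equation}\label{chi}
\cH\chi_\lambda=\zeta(z)R_\lambda(z).
\end{equation}
It is supported on $\Herm(O)$, where it is a multiple of the $K$-average of $A\mapsto\psi(\tr\varpi^{-\lambda}A)$. The $\chi_\lambda$ span the $K$-invariant Schwartz functions supported on $\Herm(O)$. In particular their span contains $\cM^+$.

\begin{lemma}\label{generate}
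The algebra $\cR_m$ is generated by $e_m^{-1}$ and the homogeneous components of $\gamma$.
\end{lemma}

\begin{proof}
We have $\gamma=(-1)^me_m\exp\big(\sum_{k\geq1}(q^{-k}-1)p_k(1/z)/k\big)$. So the subalgebra in question contains $e_m^{\pm1}$ and all the $p_k(1/z)$.
\end{proof}

\subsection{Siegel series}

Let $\Den(X,L)$ be the Siegel series of a Hermitian lattice $L$ of rank $n$, normalized as in \cite[\S3]{LZ}. Its value at $X=t^k$ is the representation density of $L$ by the self-dual lattice of rank $n+k$, divided by $\prod_{i=1}^n(1-t^iX)$. The Cho--Yamauchi formula \cite{CY}, in the Hermitian form of \cite[Theorem 3.5.1]{LZ}, is
\begin{equation}\label{CY}
\Den(X,L)=\sum_{L\subset L'\subset L'^\vee}X^{2\,\mathrm{length}(L'/L)}\prod_{j=0}^{l(L')-1}(1-t^{-j}X),
\end{equation}
where $l(L')$ is the number of non-zero parts in the type of $L'$. In particular, $\Den(1,L)$ is the number of self-dual lattices containing $L$. In terms of Gram matrices, write
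$$\Den(X,A)=\sum_j(-X)^jD_j(A),\qquad D_{i,j}=D_j\cdot1_{\{v=i+j\}},\qquad D(s,A)=q^{sv(A)}\Den(q^{-2s},A).$$
All these functions vanish on non-integral $A$. For $Y\in\Herm$, let $\delta(Y)$ be the length of $(O_E^n+YO_E^n)/O_E^n$.

\begin{lemma}\label{Siegel}
\textup{(1)} We have $\cH D_{i,j}=h_ih_j$. In particular $D_{i,j}=D_{j,i}$.

\textup{(2)} Each $D_j$ extends to a Schwartz function on $\Herm$, and $\widehat D_j(Y)=c^{-j}\pi(j-\delta(Y))$. Here $\pi$ is a function on $\mathbb Z$, independent of $j$, that vanishes on negative integers.
\end{lemma}

\begin{proof}
By (\ref{CY}), (\ref{Mac}) and theorem \ref{Hir}(1), the transform of $\Den(X,\cdot)$ is
$$\frac{\zeta(z)}{\zeta(Xz)}\prod_i\frac1{1-X^2z_i^2}=\zeta(z)\zeta(-Xz).$$
This gives (1). For (2), we use the Gauss sum $\int_{O_E^n}\psi(x^*Yx)\,dx=t^{\delta(Y)}$. The Fourier integral for representation densities then gives the identity of power series
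$$\prod_{i=1}^n(1-t^iX)\cdot\Den(X,A)=\int_{\Herm}(t^nX)^{\delta(Y)}\psi(-\tr AY)\,dY.$$
Since $t^n=-c^{-1}$, (2) holds with $\sum_k\pi(k)(-X/c)^k=\prod_i(1-t^iX)^{-1}$.
\end{proof}

\subsection{Matching of spherical functions}

Define $\phi_\lambda\in\cM^+$ by the condition that, for every integral lattice $L'$, the sum $\sum_{L\subset L'}\phi_\lambda(L)$ is $1$ if $L'$ has type $\lambda$ and $0$ otherwise. The $\phi_\lambda$ form a basis of $\cM^+$, and $\phi_0=1_0$.

Let $\Wey=\Wey_n$ be the Weyl group of type $C_n$. Let
$$P^C_\lambda(\alpha)=\sum_{w\in\Wey/\Wey_\lambda}w\Big(\alpha^\lambda\prod_{\langle\lambda,\mathsf r\rangle>0}\frac{1-t_{\mathsf r}\alpha^{-\mathsf r}}{1-\alpha^{-\mathsf r}}\Big)$$
be Macdonald's polynomial, where $t_{\mathsf r}=t$ for the short roots $\mathsf r$ and $t_{\mathsf r}=q^{-1}$ for the long roots. These polynomials form a basis of $\mathbb C[\alpha_1^{\pm1},\dots,\alpha_n^{\pm1}]^{\Wey}$ \cite[\S10]{M2}. Up to normalization, they are the spherical transforms of the orbits of the hyperspecial subgroup on $\U(2n)/\U(n)\times\U(n)$, by Hironaka and Komori \cite{HK}. This explains the following definition.

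\begin{definition}\label{match}
Let $f$ be a spherical Hecke function on $\GL_{2n}(F)$. Write
$$S(f)(\alpha,\alpha^{-1})=\sum_\lambda m_\lambda\,t^{\bn(\lambda)}\xi^{|\lambda|}P^C_\lambda(\alpha),$$
and put $\phi_f=\sum_\lambda m_\lambda\phi_\lambda$. Define the spherical function $f^{a,b}$ on $M_2$ by $S(f^{a,b})(z',z'')=S(f)(z',-z'')$.
\end{definition}

The map $f\mapsto\phi_f$ is surjective, since the $e_k(\alpha,\alpha^{-1})$ generate the $\Wey$-invariants.

We need a graded version of this matching. Let $\nu$ be a variable of degree $2$, give the $\alpha_i$ degree $1$, and let $\Wey$ act by permutations and by $\alpha_i\mapsto\nu/\alpha_i$. Put
$$\bc_n(\alpha)=\bc_A(\alpha)\prod_{i<j}\frac{1-t\nu/(\alpha_i\alpha_j)}{1-\nu/(\alpha_i\alpha_j)}\prod_i\frac1{1-\nu/\alpha_i^2},\qquad[n]!=\prod_{i=1}^n\frac{1-t^i}{1-t}.$$
Define a graded $\mathbb C[\nu^{\pm1}]$-linear map
$$\Sat:\mathbb C[z]^{S_n}[\nu^{\pm1}]\to\mathbb C[\alpha^{\pm1},\nu^{\pm1}]^{\Wey},\qquad\Sat(G)=\frac1{[n]!}\sum_{w\in\Wey}w\big(G(\alpha)\bc_n(\alpha)\big).$$
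We extend it to formal series degree by degree. Since $\sum_{S_n}w(\bc_A)=[n]!$, it sends $\sum_{S_n}w(G\bc_A)$ to $\sum_{\Wey}w(G\bc_n)$, for any $G$.

\begin{lemma}\label{constant}
For every $m\geq0$ and every $x_0$ independent of $\alpha$,
$$\sum_{w\in\Wey_m}w\Big(\bc_m(\alpha)\prod_{i=1}^m(1-x_0/\alpha_i)\Big)=[m]!.$$
\end{lemma}

\begin{proof}
By homogeneity we may take $\nu=1$. After multiplication by the Weyl denominator, the sum is the antisymmetrization of
$$\prod_i(\alpha_i-x_0)\cdot\prod_i\alpha_i^{m-i}\prod_{i<j}(1-t\alpha_j/\alpha_i)\big(1-t/(\alpha_i\alpha_j)\big).$$
The exponents of the part after the dot lie in the convex hull of the orbit of $(m-1,\dots,1,0)$. So their $\ell^1$-norm is at most $m(m-1)/2$. A monomial survives antisymmetrization only if its exponents have distinct non-zero absolute values, which requires norm at least $m(m+1)/2$. Hence no term containing $x_0$ survives. For $x_0=0$ the claim is Macdonald's formula for the Poincar\'e polynomial of $\Wey_m$, with parameter $0$ on the long roots \cite[\S10]{M2}.
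\end{proof}

\begin{lemma}\label{Satphi}
We have $\Sat\big(\cH(\xi^v\phi_\lambda)\big)\big|_{\nu=1}=t^{\bn(\lambda)}\xi^{|\lambda|}P_\lambda^C$. The map $\Sat$ is bijective.
\end{lemma}

\begin{proof}
By theorem \ref{Hir}(1) and (\ref{inversion}), summing over all sublattices multiplies the transform by $\prod(1-q^{2n-2}z_i^{-2})^{-1}$. Put
$$G=P_\lambda(z;t)\prod_{i=1}^n(1-q^{-1}z_i^{-2}).$$
Let $G^+$ be the part of its expansion in the $P_\mu$ that is indexed by partitions. Then $\cH(\xi^v\phi_\lambda)=t^{\bn(\lambda)}\xi^{|\lambda|}G^+$.

Write $R[\mu]=\sum_{S_n}w(z^\mu\bc_A)$ for $\mu\in\mathbb Z^n$. By the straightening rule \cite[III.2, Ex.~2]{M1}, $R[\mu]$ is a combination of $P_{\mu'}$ with $\min\mu'\geq\min\mu$ and $\sum_{i\geq j}\mu_i'\leq\sum_{i\geq j}\mu_i$ for all $j$. Now $G$ is a combination of the $R[\lambda-2\epsilon]$ with $\epsilon\in\{0,1\}^n$. A term with $\epsilon_i=1$ for some $i>l$ has a negative tail sum, so it contributes nothing to $G^+$. Let $G_1$ be the sum of the other terms. Their exponents are at least $-1$, so $G_1-G^+$ is a combination of $P_\mu$ with $\mu_n=-1$.

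At $\nu=1$, the formula for $\Sat$ kills such a $P_\mu$, because $\alpha^\mu\bc_n$ changes sign under $\alpha_n\mapsto\alpha_n^{-1}$. Thus $\Sat(G^+)=\Sat(G_1)$. Summing first over $\Wey_\lambda$ and using lemma \ref{constant}, we get $\Sat(G_1)=P_\lambda^C$.

So $\Sat$ is bijective at $\nu=1$, and it respects the parity of the degree. On both sides, setting $\nu=1$ identifies the part of degree $d$ with the part of the same parity as $d$. The last claim follows.
\end{proof}

\section{The identity for the unit}\label{unit}

This section proves the identity for the unit function, in a form that keeps track of the four indices $i_k$. We start with a function of $A$ times a function of $B$.

\begin{proposition}\label{two}
Let $\phi_1,\phi_2\in C_c^\infty(\Herm^\circ)$ be $K$-invariant. Let $f$ be the spherical function on $M$ with
$$\cS f(z',z'')=\cH\phi_1(z',z'')\,\cH\phi_2(t^{1-n}/z',-t^{1-n}/z'').$$
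Then $I(\phi_1\otimes\phi_2)=N(f)$.
\end{proposition}

\begin{proof}
It is enough to treat pairs with homogeneous transforms. Call such a pair good if the identity holds. Restricting proposition \ref{mirabolic}(2) to $v(y)=0$ shows that $(1_0,1_0)$ is good. Suppose that $(\phi_1,\phi_2)$ is good. We produce three other good pairs.

First, $\cS(\rho f^\vee)(z',z'')=\cS f(t^{1-n}/z',-t^{1-n}/z'')$ by (\ref{chars}) and (\ref{inversion}). So $(\phi_2,\phi_1)$ is good, by lemma \ref{tau}(2).

Second, $I(\bT\phi_1\otimes\phi_2)=N(\bT f)$ by lemma \ref{tau}(1). Restrict to a fixed value of $v(y)$ and apply theorem \ref{Hir}. We find that the pair stays good when $\cH\phi_1$ is multiplied by a homogeneous component of $\gamma$.

Third, $r(\varpi y)=r(y)+ab$. Together with (\ref{omega}), this gives
$$I\big(\phi_1(\varpi\,\cdot)\otimes\phi_2\big)=N\big(t^{-ab}(-1)^{\binom a2+\binom b2}f(\varpi\,\cdot)\big).$$
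Here both $\cH\phi_1$ and $\cS f$ have been multiplied by $t^{-\binom n2}e_n^{-1}$. So the pair stays good when $\cH\phi_1$ is multiplied by $e_n^{-1}$.

By lemma \ref{generate}, every $(\phi,1_0)$ is good, hence every $(1_0,\phi)$. A second application of the lemma finishes the proof.
\end{proof}

An \emph{orbital function} is a function $\Omega(y,i)$ of a regular $y$ and an $i\in\mathbb Z^4$ with $i_1+i_2-i_3-i_4=v(y)$. Put
$$d(y,i)=i_3+i_4+v(y-1),\qquad|i|=\sum_ki_k,\qquad\one=(1,1,1,1).$$
For a $K$-invariant function $\phi$ on $\Herm$, define
$$\Omega[\phi](y,i)=I\big(y;\ \phi(A-B)\,D_{i_1,i_2}(A)\,D_{i_3,i_4}(B)\big).$$
For a function $f(x_1,\dots,x_4)$ on $M^4$ that is unaffected by changing the bases of the $\Lambda_k$, define
$$\Omega'[f](y,i)=\sum_{\substack{(\Lambda_k)\bmod\Gamma_\cA\\v(x_k)=i_k}}\omega_y(\Lambda_3)\,\rho(x_3x_4)^{-1}f(x_1,\dots,x_4).$$
This applies in particular to spherical functions on $M_2$. The value at $(y,i)$ involves only the restriction of $\phi$, or of such a spherical function, to the set $\{v=d(y,i)\}$.

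\begin{proposition}\label{unitprop}
We have $\Omega[1_0]=\Omega'[1_{M_2(O)}]$.
\end{proposition}

\begin{proof}
Let $f_k$ be the characteristic function of the integral elements of $M$ with $v=i_k$, so $\cS f_k=h_{i_k}(z',z'')$. Then
$$\Omega'[1_{\mathfrak m(O)^4}](y,i)=N\big(y;\ f_1*(\rho f_4^\vee)*f_2*(\rho f_3^\vee)\big).$$
By proposition \ref{two} and lemma \ref{Siegel}(1), this is $I(y;D_{i_1,i_2}\otimes D_{i_3,i_4})$. The latter equals $\Omega[1_{\Herm(O)}](y,i)$, because $A$ and $B$ are integral on the support. Now restrict to $d(y,i)=0$.
\end{proof}

\section{The identity for the Hecke algebra}\label{hecke}

We extend proposition \ref{unitprop} by means of an operator $\cG$ on orbital functions. We compute $\cG$ on each side and then compare the two answers through $\Sat$.

If we fix the three indices other than $i_k$, an orbital function becomes a function of $y$ alone. Let $\tau_k$ act on these functions by $\tau$ for $k=1,2$, and by $\sigma\tau\sigma$ for $k=3,4$. It is defined when $\tau$ is being applied to elements of $\cO$. Put $\cW=\tau_4\tau_3\tau_2\tau_1$ and
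$$(\cG\Omega)(y,j)=\theta(y)\,c^{|j|-2d}\,(\cW\Omega)(y^{-1},d\one-j^*),\qquad d=d(y,j),\quad j^*=(j_2,j_1,j_4,j_3).$$
Let the variable $\nu$ act on orbital functions by
$$(\nu\Omega)(y,i)=q^{2n-1}\Omega(y,i-\one).$$
The domain of $\cG$ is a linear subspace stable under $\nu^{\pm1}$, and $\cG$ commutes with $\nu$. Indeed, $\cW$ does, and replacing $j$ by $j-\one$ lowers $d\one-j^*$ by $\one$ without changing $|j|-2d$.

\subsection{The Fourier transform in the general linear case}

\begin{proposition}\label{GLside}
For every spherical Hecke function $f$ on $M_2$, $\cG\Omega'[f]$ is defined and equals $\Omega'[\bT f]$.
\end{proposition}

\begin{proof}
Let $\bT_k$ denote $\bT$ in the variable $x_k$. Suppose that a function $f$ on $M^4$ extends to an element of $C_c^\infty(\mathfrak m\times M^3)$, with $x_k\in\mathfrak m$, whenever the valuations of the other three variables are fixed. We claim that $\tau_k\Omega'[f]=\Omega'[\bT_kf]$.

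With those valuations fixed, $\Omega'[f]=N(f_!)$, where $f_!$ is the push-forward of $\rho(x_3x_4)^{-1}f$ along $x_1x_4^{-1}x_2x_3^{-1}$. For $k=1,2$, the function $f_!$ is Schwartz on $\mathfrak m$. Also $(\bT_kf)_!=\bT(f_!)$, since $\bT$ commutes with translations. So the claim follows from lemma \ref{tau}. For $k=3,4$, apply the same argument to $\rho f_!^\vee$, which is the push-forward of $\rho(x_1x_2)^{-1}f$ along $x_3x_2^{-1}x_4x_1^{-1}$.

A Hecke function on $M_2$, extended by zero, is a Schwartz function on $\mathfrak m^4$. A bounded subset of $\mathfrak m$ meets each set $\{v=i\}$ in a relatively compact subset of $M$. So the claim applies four times in succession, and $\cW\Omega'[f]=\Omega'[\bT_4\bT_3\bT_2\bT_1f]$. Write $i=i'+i''$ for the contributions of the two components. Then
$$\bT_4\bT_3\bT_2\bT_1f(x)=q^{a|i'|+b|i''|}\,\widehat f(\tilde g^{-1}),\qquad\tilde g^{-1}=\begin{pmatrix}x_1^{-1}&x_4^{-1}\\x_3^{-1}&x_2^{-1}\end{pmatrix}.$$
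Here $\tilde g^{-1}$ is the matrix of $g_{y^{-1}}$ from $\Lambda_3\oplus\Lambda_4$ to $\Lambda_1\oplus\Lambda_2$. With $e=(y^{-1}-1)^{-1}$, we have
$$g_{y^{-1}}^{-1}=\mathrm{diag}(1,-y^{-1})\;g_{y^{-1}}\;\mathrm{diag}(ey,-e).$$
So $\tilde g$ is the matrix attached to $y^{-1}$ and the lattices $(ey\Lambda_1,e\Lambda_2,\Lambda_3,y\Lambda_4)$. Let $d=d'+d''=v(\tilde g)$. By (\ref{indices}), the indices of these lattices are $j=d\one-i^*$, and the same holds in each component. This gives a bijection between the terms of $(\cW\Omega'[f])(y,i)$ and those of $\Omega'[\bT f](y^{-1},j)$.

We compute the ratio of corresponding terms. Write $v'=v(y')$, so that $|i'|=v'+2(i_3'+i_4')$. By (\ref{omega}) and (\ref{chars}), the first component contributes
$$(-1)^{(a-1)v'}\cdot q^{a(|i'|-2d')}\cdot q^{-2b(d'-i_3'-i_4')}=t^{bv'}c^{|i'|-2d'}.$$
The second component contributes $t^{av''}c^{|i''|-2d''}$ in the same way. Hence
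$$(\cW\Omega'[f])(y,i)=\theta(y)\,c^{|i|-2d}\,\Omega'[\bT f](y^{-1},j).$$
Replace $y$ by $y^{-1}$ and use $|i|-2d=2d-|j|$.
\end{proof}

\subsection{The Fourier transform in the unitary case}

\begin{proposition}\label{Uside}
Let $k=|\lambda|$, and let $\chi_{\lambda,m}$ be the restriction of $\chi_\lambda$ to $\{v=m\}$. Then $\cG\Omega[\chi_\lambda]$ is defined, and
$$\cG\Omega[\chi_\lambda]=\sum_{m\geq0}(q\nu)^{k-m}\,\Omega[\chi_{\lambda,m}].$$
\end{proposition}

\begin{proof}
Put $Z=\varpi^{-\lambda}$. Averaging over $K$ does not change $I$. So, up to a constant, we may compute $\Omega[\chi_\lambda]$ with $\chi_\lambda(A-B)$ replaced by $\psi(\tr ZA)\psi(-\tr ZB)$. This separates the variables $A$ and $B$.

Consider $\Psi(A,i_1,i_2)=\psi(\tr ZA)D_{i_1,i_2}(A)$, a function on the set $\{v(A)=i_1+i_2\}$. Let $\bT_1$ denote $\bT$ applied with $i_2$ fixed, and let $\bT_2$ denote $\bT$ applied with $i_1$ fixed. For fixed $i_2$, $\Psi$ is a Schwartz function of $A$, and lemma \ref{Siegel}(2) gives
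$$\bT_1\Psi(A,i_1,i_2)=c^{i_1}\,\pi\big(i_2-\delta(A^{-1}+Z)\big).$$

We claim that
\begin{equation}\label{delta}
\delta(A^{-1}+Z)=v(A)-k+\delta(Z+ZAZ).
\end{equation}
For a $2n\times n$ matrix, let $\mu$ be minus the least valuation of a maximal minor. Then $\delta(Y)=\mu\binom1Y$. The number $\mu$ is unchanged by integral row operations, and right multiplication by $h$ lowers it by $v(h)$. Since $Z^{-1}$ is integral,
$$\delta(A^{-1}+Z)-v(A)=\mu\binom{A}{1+ZA}=\mu\binom{Z^{-1}}{1+ZA}=\delta(Z+ZAZ)-k.$$
This proves (\ref{delta}). It follows that
$$\bT_1\Psi(A,i_1,i_2)=c^{k}\,\widehat D_{k-i_1}(Z+ZAZ).$$
For fixed $i_1$, this is again a Schwartz function of $A$. To apply $\bT_2$, substitute $Y=Z+ZAZ$, so that $dA=c^{-2k}dY$, and use Fourier inversion. With $A^\natural=Z^{-1}A^{-1}Z^{-1}$, we get
$$\bT_2\bT_1\Psi(A,i_1,i_2)=c^{i_1+i_2-k}\,\psi(-\tr ZA^\natural)\,D_{k-i_1,k-i_2}(A^\natural).$$
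The same computation applies to the variable $B$, with $-Z$ in place of $Z$. By lemma \ref{tau}, these four operations induce $\tau_1,\dots,\tau_4$ on the orbital function.

The pair $(A^\natural,B^\natural)$ is equivalent to $(BA^{-1}B,B)$. So $\natural$ carries the orbit with parameters $(\beta,y)$ to the orbit with parameters $(\beta,y^{-1})$, and it preserves the measures. Also, $-Z$ lies in the $K$-orbit of $Z$. Using (\ref{chars}), we obtain
$$(\cW\Omega[\chi_\lambda])(y,i)=\theta(y)\,c^{|i|-2k}\,\Omega[\chi_\lambda](y^{-1},k\one-i).$$
The function $\Omega[\chi_\lambda]$ is invariant under $i\mapsto i^*$, by lemma \ref{Siegel}(1). Hence, with $d=d(y,j)$,
$$(\cG\Omega[\chi_\lambda])(y,j)=q^{2n(d-k)}\,\Omega[\chi_\lambda]\big(y,j-(d-k)\one\big).$$
The right side involves only $\chi_{\lambda,m}$ with $m=2k-d$. Since $d-k=k-m$, this is the stated formula.
\end{proof}

\subsection{Comparison of the two sides}

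For $G=\sum_s\nu^s\cH\phi_s$, write $\Omega[G]=\sum_s\nu^s\Omega[\phi_s]$. For $H\in\cR_{2n}$, write $\Omega'[H]=\Omega'[f_H]$, where $f_H$ is the spherical function on $M_2$ with $\cS f_H=H$. In both cases, a homogeneous element of degree $d$ gives an orbital function supported on $d(y,i)=d$. So the notation extends to formal series. Finally, put
$$G_H=\Sat^{-1}\big(H(\alpha,\nu/\alpha)\big).$$

\begin{theorem}\label{Refined}
For every $H\in\cR_{2n}$, we have $\Omega'[H]=\Omega[G_H]$.
\end{theorem}

\begin{proof}
For $H=1$ this is proposition \ref{unitprop}. Suppose the identity holds for a homogeneous $H$. By lemma \ref{generate}, it suffices to prove it for $e_{2n}^{-1}H$ and for the homogeneous components of $\gamma H$.

Multiplying $H$ by $e_{2n}$ replaces $f_H(g)$ by $q^{a(2a-1)+b(2b-1)}f_H(\varpi^{-1}g)$. Replacing $\Lambda_1,\Lambda_2$ by $\varpi\Lambda_1,\varpi\Lambda_2$ adds $n\one$ to $i$ and multiplies $\rho(x_3x_4)^{-1}$ by $q^{4ab}$. The total power of $q$ is $n(2n-1)$, so $\Omega'[e_{2n}^{\pm1}H]=\nu^{\pm n}\Omega'[H]$. Since $e_{2n}(\alpha,\nu/\alpha)=\nu^n$, this settles the case of $e_{2n}^{-1}H$.

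By (\ref{chi}) we can write $G_H=\sum_\lambda a_\lambda(\nu)\,\zeta(z)R_\lambda(z)$, a finite sum with $a_\lambda\in\mathbb C[\nu^{\pm1}]$. Apply $\cG$ to the identity for $H$. Propositions \ref{GLside} and \ref{Uside} and theorem \ref{Hir} give $\Omega'[\gamma H]=\Omega[G^\sharp]$, where
$$G^\sharp=\sum_\lambda a_\lambda(\nu)\,(q\nu)^{|\lambda|}\,\zeta\Big(\frac z{q\nu}\Big)R_\lambda\Big(\frac z{q\nu}\Big).$$
It remains to show that $\Sat(G^\sharp)=(\gamma H)(\alpha,\nu/\alpha)$. Consider the $\Wey$-invariant series
$$\zeta_+=\zeta(\alpha)\,\zeta(\nu/\alpha),\qquad\zeta_-=\zeta(1/q\alpha)\,\zeta\Big(\frac\alpha{q\nu}\Big),$$
and the Laurent polynomial
$$Q_\lambda=\sum_{w\in\Wey}w\Big(\alpha^\lambda\prod_{j\leq l}\Big(1-\frac1{q\alpha_j}\Big)\Big(1-\frac\nu{\alpha_j}\Big)\,\bc_n(\alpha)\Big).$$
We have $\zeta(\alpha)=\zeta_+\prod_{j=1}^n(1-\nu/\alpha_j)$. In $\Sat(\zeta R_\lambda)$, sum first over the subgroup $\Wey_{n-l}$ acting on the last $n-l$ variables. The product of the factors of $\bc_n$ that involve one of the first $l$ variables is invariant under this subgroup. So lemma \ref{constant} allows us to drop the factors $1-\nu/\alpha_j$ with $j>l$, and
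$$\Sat(\zeta R_\lambda)=\zeta_+Q_\lambda.$$
Next,
$$(q\nu)^{|\lambda|}R_\lambda\Big(\frac z{q\nu}\Big)=\sum_{w\in S_n}w\Big(z^\lambda\prod_{j\leq l}\Big(1-\frac\nu{z_j}\Big)\bc_A(z)\Big),\qquad\zeta\Big(\frac\alpha{q\nu}\Big)=\zeta_-\prod_{j=1}^n\Big(1-\frac1{q\alpha_j}\Big).$$
The two linear factors have exchanged roles, so the same argument gives
$$\Sat\Big((q\nu)^{|\lambda|}\zeta\Big(\frac z{q\nu}\Big)R_\lambda\Big(\frac z{q\nu}\Big)\Big)=\zeta_-Q_\lambda.$$
Therefore $\sum_\lambda a_\lambda Q_\lambda=\zeta_+^{-1}H(\alpha,\nu/\alpha)$, and $\Sat(G^\sharp)=\zeta_-\zeta_+^{-1}H(\alpha,\nu/\alpha)$. Since $\zeta_-\zeta_+^{-1}=\gamma(\alpha,\nu/\alpha)$, the proof is complete.
\end{proof}

\begin{remark}
\textup{Here is a check on the normalizations. Take $a=b=1$, $H=e_2$ and $i=\one$. Suppose that $y'$ and $y''$ are integral, and that $y',y'',0,1$ are distinct modulo $\varpi$. Then $G_H=e_2(z)+(1+t)\nu$. Counting lattices directly gives $2q^3-4q^2$ on the general linear side, and $-q\big((q+1)-(1-q)^2\big)+(1-q^{-1})q^3$ on the unitary side. These agree.}
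\end{remark}

\subsection{Summing the identity}

For $\phi\in\cM^+$, put
$$J(y,\phi,s_1,s_2)=\sum_\beta\kappa(\beta)\sum_{L\bmod\Gamma}\phi\big((A-B)|_L\big)\,D(s_1,A|_L)\,D(s_2,B|_L),$$
where $A=\langle\beta y\rangle$, $B=\langle\beta\rangle$, and $L$ runs over the lattices in $\cA_E$. The sum is finite, since $A|_L$ and $B|_L$ are integral with bounded valuation on its support. Define the transfer factor
$$\Delta(y)=(-1)^{v(y''-1)}\,t^{\,r(y)-bv(y'-1)-av(y''-1)}.$$
It equals $1$ in the stable case.

\begin{theorem}\label{Family}
For every regular $y$ and every spherical Hecke function $f$ on $\GL_{2n}(F)$,
$$\Orb(y,f^{a,b},s_1,s_2)=\Delta(y)\,J(y,\phi_f,s_1,s_2).$$
\end{theorem}

\begin{proof}
Take $H=S(f)$ in theorem \ref{Refined}, and apply to both sides the functional
$$\mathcal E(\Omega)=\sum_i(-1)^{i_1+i_3}\,\xi^{-d(y,i)}\,q^{-s_1(i_1-i_2)-s_2(i_3-i_4)}\,\Omega(y,i).$$
The sums are finite. Since $\xi^2=q^{2n-1}$, we have $\mathcal E(\nu\Omega)=\mathcal E(\Omega)$.

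By lemma \ref{Satphi}, $G_H|_{\nu=1}=\cH(\xi^v\phi_f)$. Also $D(s,A)=\sum(-1)^{i_1}q^{-s(i_1-i_2)}D_{i_1,i_2}(A)$. Hence
$$\mathcal E(\Omega[G_H])=t^{r(y)}J(y,\phi_f,s_1,s_2).$$
On the other side, (\ref{chars}) and (\ref{indices}) give
$$\xi^{-v(g)}\rho(x_3x_4)^{-1}f_H(g)=\rho(y-1)\,\big(q^{1/2-a}\big)^{v'(g)}\big(-q^{1/2-b}\big)^{v''(g)}f_H(g)=\rho(y-1)\,f^{a,b}(g).$$
So $\mathcal E(\Omega'[H])=(\varepsilon\rho)(y-1)\Orb(y,f^{a,b},s_1,s_2)$. Finally, $\Delta(y)=t^{r(y)}/(\varepsilon\rho)(y-1)$.
\end{proof}

\section{Proof of the main theorem}\label{final}

A non-zero $x\in\mathbb V$ defines a divisor $\cZ(x)$ on $\mathcal N$ \cite{KR}. For a lattice $L\subset\mathbb V$ with basis $x_1,\dots,x_m$, the cycle $\cZ(L)$ is the class of $\cO_{\cZ(x_1)}\otimes^{\mathbb L}\dots\otimes^{\mathbb L}\cO_{\cZ(x_m)}$ in $K$-theory with supports. It does not depend on the basis \cite{Ho,LZ}. Put $\partial\!\Den(L)=-\frac d{dX}\Den(X,L)|_{X=1}$.

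\begin{theorem}[Li--Zhang \cite{LZ}]\label{LZ}
For every lattice $L\subset\mathbb V$ of full rank, $\chi(\mathcal N,\cZ(L))=\partial\!\Den(L)$.
\end{theorem}

Let $(W,W')$ be a regular pair with invariant $y$. The two projections identify $\mathbb V$ with the orthogonal sum of $(W',A)$ and $(W',-B)$, and $W'$ with the diagonal. Conversely, if $v(y)$ is odd and $\langle\beta y\rangle$ is split, then $\langle-\beta\rangle$ is non-split, and their orthogonal sum is isomorphic to $\mathbb V$. So the $\U(\mathbb V)$-orbits of pairs with invariant $y$ correspond to the classes $\beta$ for which $\langle\beta y\rangle$ is split, and each stabilizer is $T$. We write $\kappa(W,W')=\kappa(\beta)$.

\begin{lemma}\label{intlemma}
For every regular pair and every $\phi\in\cM^+$, the sum \textup{(\ref{defint})} is finite, and
$$\Int(W,W',\phi)=\sum_{L\bmod\Gamma}\phi\big((A-B)|_L\big)\Den(1,A|_L)\,\partial\!\Den(B|_L).$$
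\end{lemma}

\begin{proof}
Since $B$ is non-degenerate, $\mathbb V=W\oplus W'$. By theorem \ref{LZ}, the Euler characteristic in (\ref{defint}) is $\partial\!\Den(L_0\oplus L)$. If the projection of $L$ to $W$ is not contained in $L_0=L_0^\vee$, then $L_0\oplus L$ is not integral, and this number is zero.

Otherwise $L_0\oplus L$ is the orthogonal sum of $L_0$ and the projection of $L$ to $W^\perp$. The latter has Gram matrix $-B|_L$, which is equivalent to $B|_L$. By (\ref{CY}), a self-dual orthogonal summand does not change the Siegel series. So the Euler characteristic is $\partial\!\Den(B|_L)$. For given $L$, the number of self-dual $L_0$ containing its projection to $W$ is $\Den(1,A|_L)$. Finally, $\Gamma$ acts freely on the lattices $L$, and only finitely many classes contribute, as in the definition of $J$.
\end{proof}

Put
$$\Int^\kappa(y,\phi)=\sum_{(W,W')}\kappa(W,W')\Int(W,W',\phi),$$
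where the sum is over the orbits with invariant $y$. In the stable case we write $\Int^{\mathrm{st}}$.

\begin{theorem}[Main Theorem]\label{Main}
Let $n=a+b$, and let $y=(y',y'')$ be regular with $v(y)$ odd. For every spherical Hecke function $f$ on $\GL_{2n}(F)$, we have $\Orb(y,f^{a,b},0,0)=0$ and
$$\frac d{ds}\Orb(y,f^{a,b},0,s)\Big|_{s=0}=2\log q\cdot\Delta(y)\,\Int^\kappa(y,\phi_f).$$
\end{theorem}

\begin{proof}
Set $s_1=0$ in theorem \ref{Family}. The factor $D(0,A|_L)=\Den(1,A|_L)$ vanishes unless $\langle\beta y\rangle$ is split. So the sum over $\beta$ becomes a sum over the orbits of pairs $(W,W')$. For these, $B$ is non-split, and therefore $\Den(1,B|_L)=0$. This gives the vanishing at $s=0$, and also
$$\frac d{ds}D(s,B|_L)\Big|_{s=0}=2\log q\cdot\partial\!\Den(B|_L).$$
The theorem now follows from lemma \ref{intlemma}.
\end{proof}

The case $b=0$ is theorem \ref{intro main}. Every character of $\cA^\times/\mathrm{Nm}(\cA_E^\times)$ equals $\pm\kappa$ for some decomposition of $\cA$. So Fourier inversion on this finite group recovers each $\Int(W,W',\phi)$ from the main theorem.

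We can also eliminate the general linear groups, and obtain an arithmetic counterpart of Leslie's endoscopic fundamental lemma \cite{Le}.

\begin{corollary}
Suppose that $v(y')$ is odd and $v(y'')$ is even, and write $f^{a,b}=\sum_kf_k'\otimes f_k''$. Then
$$\Delta(y)\,\Int^\kappa(y,\phi_f)=\sum_k\Int^{\mathrm{st}}(y',\phi_{f_k'})\;J^{\mathrm{st}}(y'',\phi_{f_k''},0,0),$$
where the two factors on the right are the stable quantities in ranks $a$ and $b$.
\end{corollary}

\begin{proof}
The orbital integral of $f_k'\otimes f_k''$ is a product, and its first factor vanishes at the origin. Apply the Leibniz rule. Then use theorem \ref{Main} in rank $a$ and theorem \ref{Family} in rank $b$.
\end{proof}

\begin{remark}
\textup{The factor $J^{\mathrm{st}}(y'',\phi,0,0)$ is a stable orbital integral on $\U(2b)/\U(b)\times\U(b)$. Indeed, for $\phi=\phi_\lambda$ it counts, modulo $\Gamma$, the self-dual lattices of the form $L_0\oplus L_1\subset W\oplus W^\perp$ whose intersection with $W'$ has type $\lambda$.}
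\end{remark}

\end{document}
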